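\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\tr}{tr}
\newcommand{\OO}{\mathcal O}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\fH}{\mathfrak H}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\renewcommand{\AA}{\mathbb A}

\title[Counting wildly ramified local systems]{Deligne's counting conjecture for wildly ramified local systems in general position}
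\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using Kottwitz representatives of twisted conjugacy classes, we prove Deligne's conjecture on the number of Frobenius-fixed $\ell$-adic local systems on a curve for local monodromies in general position, each of which is multiplicity free or scalar on wild inertia. The rank, the characteristic and the depth of the ramification are arbitrary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Dr}, Drinfeld counted the irreducible rank two local systems on a projective curve over $\overline{\mathbb F}_q$ that are fixed by the $m$-th power of Frobenius. As a function of $m$, the answer looks like the number of $\mathbb F_{q^m}$-points of a variety. Deligne \cite{De} conjectured that this persists in every rank and with prescribed local monodromy.

Deligne and Flicker \cite{DF} treated principal unipotent monodromy at two or more points. H.~Yu proved the conjecture in the unramified case \cite{Yu1}, for tame ramification in rank two \cite{Yu2}, and for tame regular semisimple monodromy in general position \cite{Yu3}. To our knowledge, all previous general results in rank at least two assume tame ramification.

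In this paper we prove the conjecture in general position with wild ramification. In particular, we allow primitive wild monodromy, which is not induced from a character of a tame extension.

\subsection{Main result}
Let $X$ be a smooth projective geometrically connected curve over $k=\mathbb F_q$, of characteristic $p\ne\ell$. Let $S$ be a nonempty finite set of closed points, and write $\overline X$, $\overline S$ for the base changes to $\overline k$. For each $x\in\overline S$, fix an $n$-dimensional $\overline{\mathbb Q}_\ell$-representation $R_x$ of the inertia group at $x$, with finite image. We assume that the collection $R=(R_x)$ is stable under Frobenius.

Let $E(R)$ be the set of isomorphism classes of irreducible local systems on $\overline X\setminus\overline S$ whose monodromy at each $x$ has semisimplification $R_x$. Frobenius permutes $E(R)$. Let $N(m)$ be the number of fixed points of its $m$-th power.

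A \emph{Lefschetz function} is a function $m\mapsto\sum_i a_i\alpha_i^m$, where the sum is finite, $a_i\in\ZZ$, and the $\alpha_i$ are $q$-Weil integers.

\begin{conjecture}[{\cite[Conjecture 2.15(i)]{De}}]\label{conj}
The function $N(m)$ is a Lefschetz function.
\end{conjecture}

We say that $R$ is \emph{in general position} if there is no collection of subrepresentations $R'_x\subseteq R_x$, all of the same dimension strictly between $0$ and $n$, such that the $\det R'_x$ are the local monodromies of a rank one local system on $\overline X\setminus\overline S$. This holds, for example, if some $R_x$ is irreducible.

\begin{theorem}\label{main}
Assume
\begin{enumerate}
\item The collection $R$ is in general position.
\item For each $x$, either $R_x$ is multiplicity free, or wild inertia acts on $R_x$ by scalars.
\end{enumerate}
Then $N(m)$ is a Lefschetz function. In particular, $\exp\sum_{m\ge1}N(m)t^m/m$ is a rational function of $t$.
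\end{theorem}

\begin{remark}
Condition (2) is automatic when $n=2$. When $R_x$ is multiplicity free, prescribing the monodromy at $x$ is the same as prescribing its semisimplification. We do not prove Conjecture \ref{conj} when (1) or (2) fails, and we do not address the other parts of Deligne's conjecture.
\end{remark}

\subsection{Outline of proof of Theorem \ref{main}}
By the Langlands correspondence, $N(m)$ is the dimension of a space of cusp forms over $k_m=\mathbb F_{q^m}$, cut out by a type at each point of $S$. The difficulty is that these types live on a different group for each $m$. We need their characters to be the trace functions of a single complex of sheaves.

We start with a Bushnell--Kutzko type over $k$ and lift it to every $k_m$ by explicit formulas. The tool is the one Wang \cite{W} uses for the twisted Gan--Gross--Prasad conjecture, which goes back to Kottwitz \cite{K80,K86}: each twisted conjugacy class is represented by an integral polynomial in its own norm. In \cite{W}, this choice removes a Weil representation factor and turns a twisted orbital integral into an ordinary one. It does both jobs here. It computes the twisted character of the Weil representation inside a type (Proposition \ref{heis}), and it gives a fundamental lemma (Lemma \ref{FL}).

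The fundamental lemma shows that the lifted type occurs in the representations with the prescribed monodromy. We then show that its dimension is at most the Plancherel measure of these representations. This forces it to occur in them exactly once, and to occur nowhere else.

Some other ideas are borrowed. The lifting of linear characters by a noncommutative determinant is due to Boyarchenko and Drinfeld \cite{B}. Our reduction to subalgebras is modeled on \cite{Ha,B}. Shintani lifts of Weil representations were studied in \cite{HW,IT}, and the link between volumes of types and Plancherel measures comes from \cite{BHK}.

\subsection{Notation and measures}
Fix an isomorphism $\overline{\mathbb Q}_\ell\cong\CC$. For a $k$-vector space $A$, put $A_m=A\otimes_kk_m$, and let $\sigma$ be the Frobenius of $k_m/k$. We write $a_{p'}$ for the prime-to-$p$ part of an integer $a$, and $\chi_\lambda$ for the character of a representation $\lambda$. For a local field with ring of integers $\OO$, the Haar measure on $\GL_n$ gives $\GL_n(\OO)$ volume $1$.

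\section{Kottwitz representatives}

\subsection{The norm map}
Let $G$ be a connected linear algebraic group over $k$. For $\gamma\in G(k_m)$, write $\gamma=h^{-1}\sigma(h)$ with $h\in G(\overline k)$, and put $\Nm\gamma=\sigma^m(h)h^{-1}$. We recall the standard properties of this map \cite{Shi,DM}. It induces a bijection from $\sigma$-conjugacy classes in $G(k_m)$ to conjugacy classes in $G(k)$. It is functorial in $G$, and it is the usual norm if $G$ is commutative. It preserves the orders of centralizers, so it commutes with induction from connected subgroups.

\begin{definition}
A representation $\lambda_m$ of $G(k_m)$ is a \emph{lift} of a representation $\lambda$ of $G(k)$ if it extends to $G(k_m)\rtimes\langle\sigma\rangle$ in such a way that
\[
\tr\lambda_m(\gamma\sigma)=\epsilon\,\chi_\lambda(\Nm\gamma)
\]
for all $\gamma$, with a fixed sign $\epsilon$.
\end{definition}

Lifts are compatible with inflation, tensor products, and induction from connected subgroups.

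From now on $G$ is the unit group of a finite dimensional $k$-algebra, or the group $1+I$ for a finite dimensional nilpotent $k$-algebra $I$.

\begin{definition}
An element $\gamma\in G(k_m)$ is a \emph{Kottwitz element} for $\delta\in G(k)$ if $\gamma\in k_m[\delta]$ and $\gamma\sigma(\gamma)\cdots\sigma^{m-1}(\gamma)=\delta$.
\end{definition}

\begin{lemma}\label{kott}
Every $\delta$ has a Kottwitz element $\gamma$, and $\Nm\gamma$ is conjugate to $\delta$. Hence every $\sigma$-conjugacy class contains a Kottwitz element.
\end{lemma}
\begin{proof}
The intersection of $G$ with $k[\delta]$ is a connected commutative group, so its norm is surjective. The rest follows from the functoriality and bijectivity of $\Nm$.
\end{proof}

\subsection{Geometric families}
\begin{definition}
Let $Y$ be a $k$-scheme of finite type. A family of functions $f_m\colon Y(k_m)\to\CC$, $m\ge1$, is \emph{geometric} if there are a mixed $\ell$-adic complex $A$ on $Y$ and a connected linear algebraic group $H$ over $k$ such that $|H(k_m)|f_m$ is the trace function of $A$ on $Y(k_m)$ for every $m$.
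\end{definition}

Geometric families are stable under sums, products, pullback, and summation along fibers. They are stable under induction from a connected subgroup $B\subseteq G$, which is summation along $(x,b)\mapsto xbx^{-1}$ followed by division by $|B(k_m)|$.

They are also stable under Weil restriction. Given a geometric family on $Y$ over $k_d$, consider the function on $(\Res_{k_d/k}Y)(k_m)=Y(k_d\otimes k_m)$ obtained by multiplying over the factors of $k_d\otimes k_m$. It comes from the external product of the conjugates of $A$ and the group $\Res_{k_d/k}H$.

Finally, if $\xi$ is a linear character of $G(k)$, then $(\xi\circ\Nm)_m$ is geometric. It comes from a rank one summand of the direct image under the Lang covering.

\begin{lemma}\label{lef}
Let $(f_m)$ be geometric, and suppose $s(m)=\sum_{y\in Y(k_m)}f_m(y)$ is an integer for all $m$. Then $s$ is a Lefschetz function.
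\end{lemma}
\begin{proof}
By the trace formula and \cite{W2}, $|H(k_m)|s(m)$ is an integral combination of $m$-th powers of Weil numbers. We have
\[
|H(k_m)|=q^{m\dim H}\prod_j(1-\omega_j^m),
\]
where each $\omega_j$ is a root of unity times a negative power of $q$. Expanding the inverse gives an absolutely convergent series $s(m)=\sum_\beta b_\beta\beta^m$. Here $b_\beta\in\ZZ$, and the $\beta$ are distinct Weil numbers tending to $0$. Therefore
\[
\sum_{m\ge1}s(m)t^m=\sum_\beta b_\beta\frac{\beta t}{1-\beta t}
\]
is meromorphic on $\CC$. A power series with integer coefficients that is meromorphic in a disc of radius greater than $1$ is rational \cite{Bo}. So only finitely many $b_\beta$ are nonzero. The corresponding $\beta$ are algebraic integers by Fatou's lemma.
\end{proof}

\subsection{Linear characters}
Let $\Lambda$ be a finite dimensional $k$-algebra with radical $\fr$. Let $I\subseteq\fr$ be an ideal and $\xi$ a linear character of $1+I$. Put $\xi_m=\xi\circ\Nm$ and
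\[
B_\xi=\{a\in\Lambda:\xi(1+ab)=\xi(1+ba)\text{ for all }b\in I\}.
\]

\begin{lemma}\label{lin}
\begin{enumerate}
\item The function $\xi_m$ is a linear character of $1+I_m$.
\item The set $B_\xi$ is a subalgebra, and $B_\xi^\times$ is the stabilizer of $\xi$ in $\Lambda^\times$.
\item Let $I'\subseteq\fr$ be an ideal and let $a\in\Lambda$ satisfy $aI'+I'a\subseteq I$. Then $\xi(1+ab)=\xi(1+ba)$ for all $b\in I'$ if and only if $\xi_m(1+ab)=\xi_m(1+ba)$ for all $b\in I'_m$.
\item If $B_\xi=\Lambda$, then $B_{\xi_m}=\Lambda_m$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The ring $A=k\oplus I$ is local. For $\gamma\in1+I_m$, take the Dieudonn\'e determinant of left multiplication by $\gamma$ on the free right $A$-module $A_m$. This defines a homomorphism to the abelianization of $A^\times=k^\times\times(1+I)$, as in \cite[\S4]{B}. It is $\sigma$-invariant, because $\sigma$ is an $A$-linear automorphism of $A_m$. If $\gamma$ is a Kottwitz element for $\delta$, the matrix has entries in the commutative local ring $k[\delta]$ and has determinant $\delta$. By Lemma \ref{kott}, the composite of this homomorphism with $\xi$ is $\xi_m$.

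(2) The set $B_\xi$ contains $k$ and is closed under multiplication. Since $1+ab=a(1+ba)a^{-1}$ for a unit $a$, a unit lies in $B_\xi$ exactly when it fixes $\xi$. In particular $1+I\subseteq B_\xi$. Let $a,a'\in B_\xi$ and $b\in I$. Then $a''=(1+ab)^{-1}a'$ lies in $B_\xi$, and
\[
1+(a+a')b=(1+ab)(1+a''b),\qquad 1+b(a+a')=(1+ba)(1+ba'').
\]
Hence $a+a'\in B_\xi$.

(3) With the product $b\circ b'=bab'$, the space $I'$ is a nilpotent algebra. The maps $b\mapsto ab$ and $b\mapsto ba$ are homomorphisms from it to $I$. The two conditions say that the two pullbacks of $\xi$, respectively of $\xi_m$, agree. They are equivalent because $\Nm$ is functorial and surjective on classes.

(4) By (2) and (3), $B_{\xi_m}$ is a $k_m$-subalgebra containing $\Lambda$.
\end{proof}

\section{Lifting of Heisenberg types}

\subsection{Finite general linear and unitary groups}
Let $k'/k$ be a finite extension and $\overline G=\Res_{k'/k}\GL_f$. Let $T$ be a maximal torus of $\overline G$ and $\vartheta$ a character of $T(k)$. Let $\rho_m$ be the unique constituent of the Gelfand--Graev representation of $\overline G(k_m)$ in the Lusztig series of $(T,\vartheta\circ\Nm)$.

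\begin{theorem}\label{red}
The characters of the $\rho_m$ form a geometric family. If $\rho_1$ is cuspidal, then $\rho_m$ is a lift of $\rho_1$, of dimension $|\overline G(k_m)|_{p'}/|T(k_m)|$.
\end{theorem}
\begin{proof}
For $k'=k$ this is known. The $\chi_{\rho_m}$ are the trace functions of the sign-isotypic summand of the complex induced from the Kummer sheaf of $\vartheta$ \cite{L90,Sho}; see also \cite[\S1]{L06}. The lifting is Shintani's theorem \cite{Shi}, in the explicit form given in \cite{SZ08}.

In general, the first assertion follows by Weil restriction. For the second, put $k''=k'k_m$ and write $k'\otimes k_m\cong(k'')^c$. Then $\sigma$ permutes the factors cyclically, and $\sigma^c$ acts on each by a generator $\phi$ of $\Gal(k''/k')$. We have $\rho_m=(\rho'')^{\boxtimes c}$, where $\rho''$ is the lift of $\rho_1$ to $\GL_f(k'')$. The trace of $(\gamma,1,\dots,1)\sigma$ on $\rho_m$ is the trace of $\gamma\phi$ on $\rho''$. So we need Shintani's identity with $\phi$ in place of the Frobenius $\phi_0$ of $k''/k'$.

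Write $\phi=\phi_0^a$, with $a$ prime to the order of $\GL_f(k'')\rtimes\langle\phi_0\rangle$. If $\gamma_0$ is a Kottwitz element for $\delta$, then $(\gamma_0\phi_0)^a=\gamma\phi$, where $\gamma$ is a Kottwitz element for $\delta^a$. Now apply the Galois automorphism $\zeta\mapsto\zeta^a$ to the identity for $\gamma_0\phi_0$.
\end{proof}

\begin{theorem}[G\'erardin \cite{G}]\label{ger}
Let $V$ be a nondegenerate skew-Hermitian space over $\mathbb F_{Q^2}$, with form $h$, and let $\psi$ be a nontrivial character of $\mathbb F_Q$. There is a central extension of $V$ by $\CC^\times$, with commutator $\psi(\operatorname{Tr}h)$ and with an action of $\mathrm U(V)$, whose Heisenberg representation extends to the semidirect product with $\mathrm U(V)$. The extension has trace $(-1)^{\dim V}(-Q)^{\dim V^u}$ at $u\in\mathrm U(V)$.
\end{theorem}

\subsection{Heisenberg triples}
\begin{definition}
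A \emph{Heisenberg triple} $(\Lambda,I,\theta)$ consists of the following.
\begin{enumerate}
\item A finite dimensional $k$-algebra $\Lambda$ with radical $\fr$, such that $\overline\Lambda=\Lambda/\fr$ is simple, say $\overline\Lambda\cong M_f(k')$.
\item An ideal $I$ with $\fr^2\subseteq I\subseteq\fr$.
\item A $\Lambda^\times$-invariant linear character $\theta$ of $1+I$, such that the commutator pairing $\beta(x,y)=\theta([1+x,1+y])$ on $V=\fr/I$ is nondegenerate.
\end{enumerate}
\end{definition}

Such a $\Lambda$ is spanned by its units, so $B_\theta=\Lambda$. For $x,y\in\fr$ and $y'=y(1+y)^{-1}$, we have
\[
(1+xy')(1+y)=(1+x)(1+y)(1+y'x)(1+x)^{-1}.
\]
Since $y'\equiv y$ modulo $I$, this gives
\begin{equation}\label{beta}
\beta(x,y)=\theta(1+xy)\,\theta(1+yx)^{-1}.
\end{equation}
Together with $B_\theta=\Lambda$, it follows that for $a\in\overline\Lambda$,
\begin{equation}\label{bal}
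\beta(ax,y)=\beta(x,ya),\qquad\beta(xa,y)=\beta(x,ay).
\end{equation}

By Lemma \ref{lin}(4), the same formulas hold for the pairing $\beta_m$ that $\theta_m$ defines on $V_m$. The radical of $\beta_m$ is a $\sigma$-stable $k_m$-subspace. It meets $V$ trivially, by \eqref{beta} and Lemma \ref{lin}(3). Hence $\beta_m$ is nondegenerate.

\begin{proposition}\label{heis}
Let $(\Lambda,I,\theta)$ be a Heisenberg triple. Let $\lambda=\kappa\otimes\rho$ be a representation of $\Lambda^\times$, where $\kappa$ restricts to the irreducible representation of $1+\fr$ above $\theta$, and $\rho$ is an irreducible cuspidal representation of $\overline\Lambda^\times$. Put $t=f[k':k]$ and $T=\Res_{k_t/k}\mathbb G_m$. Then there are lifts $\lambda_m$ of $\lambda$, with $\lambda_1=\lambda$, having the following properties.
\begin{enumerate}
\item The group $1+I_m$ acts on $\lambda_m$ by $\theta_m$.
\item The characters of the $\lambda_m$ form a geometric family.
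\item We have $\dim\lambda_m\le|V|^{m/2}\,|\overline\Lambda_m^\times|_{p'}/|T(k_m)|$, with equality for $m=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to find one extension $\omega_1$ to $\Lambda^\times$ of the irreducible representation of $1+\fr$ above $\theta$, and lifts $\omega_m$ of dimension $|V|^{m/2}$ satisfying (1) and (2). Indeed, then $\lambda=\omega_1\otimes\rho'$, where $\rho'$ is a twist of $\rho$ by a linear character. If $\rho'$ is cuspidal, take $\lambda_m=\omega_m\otimes\rho'_m$, using Theorem \ref{red}. Otherwise $\overline\Lambda^\times=\GL_2(\mathbb F_2)$ and $\rho'$ is trivial, and we take $\lambda_m=\omega_m$.

\smallskip
\emph{Step 1: reduction to the anisotropic case.} Let $U\subseteq V$ be a maximal isotropic sub-bimodule, and let $I'\subseteq\fr$ be its preimage. Choose a linear character $\xi$ of $1+I'$ extending $\theta$, and put $B=B_\xi$. The group $1+\fr$ acts transitively on the set of such extensions. Hence $\Lambda^\times=B^\times(1+\fr)$, so $B$ maps onto $\overline\Lambda$. Moreover $B\cap\fr$ is the preimage of $U^\perp$.

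Thus $(B,I',\xi)$ is a Heisenberg triple with space $U^\perp/U$. If we can construct the $\omega_m$ for this triple, then their inductions to $\Lambda_m^\times$ have the required properties. So we may assume that $V$ has no nonzero isotropic sub-bimodule.

\smallskip
\emph{Step 2: the Hermitian structure.} Write $V=\bigoplus V_\iota$ over $\iota\in\Gal(k'/k)$, where $va=\iota(a)v$ for $v\in V_\iota$ and $a\in k'$. By \eqref{bal}, $V_\iota$ is orthogonal to $V_{\iota'}$ unless $\iota\iota'=1$. So $V_\iota=0$ if $\iota^2\ne1$.

Suppose $V_1\ne0$. Then it contains a vector $v\neq0$ with $av=va$ for all $a\in\overline\Lambda$. The additive character $c\mapsto\beta(v,cv)$ takes the value $\beta(av,bv)$ at both $ab$ and $ba$. It therefore kills commutators and squares, and these generate $M_f(k')$ additively. So $\overline\Lambda v$ is isotropic, a contradiction.

Hence either $V=0$, or $V=V_\iota$ with $\iota$ of order two. In the second case write $|k'|=Q^2$, and regard $V_m$ as a $k'$-space by left multiplication. Then $\beta_m(av,w)=\beta_m(v,\iota(a)w)$, so $\beta_m=\psi(\operatorname{Tr}h)$ for a skew-Hermitian form $h$ over $k'$. The group $\overline\Gamma=\overline\Lambda_m^\times\rtimes\langle\sigma\rangle$ acts on $V_m$ by unitary transformations.

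\smallskip
\emph{Step 3: a linear character.} By Wedderburn's theorem, we may regard $\overline\Lambda$ as a subalgebra of $\Lambda$. Put $C=\overline\Lambda\oplus I$. Let $\theta^\flat_m$ be the linear character of $C_m^\times$ that extends $\theta_m$ and is trivial on $\overline\Lambda_m^\times$. We claim that
\begin{equation}\label{flat}
\theta^\flat_m=\theta_1^\flat\circ\Nm.
\end{equation}

Let $\delta=su\in C^\times$ be a Jordan decomposition. Choose Kottwitz elements $\gamma_s$ for $s$ and $\gamma_u$ for $u$, with $\gamma_u$ unipotent. Then $\gamma_s\gamma_u$ is a Kottwitz element for $\delta$. The elements $s$ and $\gamma_s$ have order prime to $p$, so the characters in question are trivial on them.

The element $u$ lies in $1+\mathfrak n+I$ for a nilpotent subalgebra $\mathfrak n\subseteq\overline\Lambda$. By Lemma \ref{lin}(1), both sides of \eqref{flat} are linear characters on $1+\mathfrak n_m+I_m$. They agree on $1+\mathfrak n_m$ and on $1+I_m$, so they agree at $\gamma_u$. This proves \eqref{flat}. If $V=0$, we take $\omega_m=\theta_m^\flat$ and are done.

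\smallskip
\emph{Step 4: the Weil representation.} Push out $1+\fr_m$ along $\theta_m$ to obtain a central extension of $V_m$ by $\CC^\times$. It has the same commutator as the extension in Theorem \ref{ger}. The isomorphisms between the two extensions form a torsor under $\Hom(V_m,\CC^\times)$, and $\overline\Gamma$ acts on this torsor.

The central subgroup $k'^\times\subseteq\overline\Gamma$ has order prime to $p$. It acts on $V_m$ by $a\mapsto a/\iota(a)$, so it has no nonzero fixed vector. It therefore has a unique fixed point on the torsor, and this point is fixed by $\overline\Gamma$.

We obtain a representation $\Omega$ of $\Gamma=\Lambda_m^\times\rtimes\langle\sigma\rangle$ extending the Heisenberg representation of $1+\fr_m$. Put $D=C_m^\times\rtimes\langle\sigma\rangle$ and $\nu=\dim_{k'}V$, and extend $\theta_m^\flat$ to $D$ by $\theta_m^\flat(\sigma)=1$. For $d\in D$,
\[
\chi_\Omega(d)=(-1)^{m\nu}(-Q)^{\dim_{k'}V_m^d}\,\theta_m^\flat(d).
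\]
We claim that
\begin{equation}\label{ind}
\chi_\Omega=\Ind_D^\Gamma F_m,\qquad F_m(d)=(-1)^{m\nu}(-Q)^{-\dim_{k'}V_m^d}\,\theta_m^\flat(d).
\end{equation}
We have $F_m(d)=\chi_\Omega(d)/|V_m^d|$, and $V_m^d$ is the set of fixed points of $d$ on $\Gamma/D$. So the induced function agrees with $\chi_\Omega$ on conjugates of $D$ and vanishes elsewhere. Its inner product with $\chi_\Omega$ is $1$ by Frobenius reciprocity. Since $\chi_\Omega$ has norm $1$, the claim follows.

Let $\omega_m$ be the restriction of $\Omega$ to $\Lambda_m^\times$. Let $\gamma$ be a Kottwitz element for $\delta\in C^\times$. Then $\gamma\sigma$ is a semilinear operator on $V_m$ with $m$-th power $\delta$. By Galois descent, $V_m^{\gamma\sigma}$ is a $k$-form of $V^\delta\otimes k_m$, so $|V_m^{\gamma\sigma}|=|V^\delta|$. With \eqref{flat}, this gives
\[
F_m(\gamma\sigma)=(-1)^{(m-1)\nu}F_1(\delta).
\]
Since $\Nm$ commutes with induction, $\omega_m$ is a lift of $\omega_1$.

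Finally, choose $\alpha$ with $\alpha^{[k':k]}=-Q$. For $g\in C_m^\times$, we have
\[
F_m(g)=(-1)^{m\nu}\alpha^{-me(g)}\,\theta_1^\flat(\Nm g),\qquad e(g)=\dim_{k_m}V_m^g.
\]
The function $e$ is constructible and $\alpha$ is a Weil number, so this family is geometric. By \eqref{ind}, so is $(\chi_{\omega_m})$.
\end{proof}

\section{Fundamental lemma and local test functions}

Throughout this section, $F=k(\!(\varpi)\!)$ and $\OO=k[\![\varpi]\!]$. We put $K_m=\GL_n(\OO_m)$ and $K=K_1$. The \emph{type} of an irreducible smooth representation of $\GL_n(F_m)$ is the semisimplification of the restriction to inertia of its Langlands parameter \cite{LRS}. Our local result is the following.

\begin{theorem}\label{local}
Let $R$ be an $n$-dimensional representation of inertia with finite image, invariant under the Weil group of $F$. Assume that $R$ is multiplicity free or scalar on wild inertia. Then there are an integer $r$ and representations $\tau_m$ of $\GL_n(\OO_m/\varpi^r)$ with the following properties.
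\begin{enumerate}
\item The characters of the $\tau_m$ form a geometric family.
\item If an irreducible representation $\Pi$ of $\GL_n(F_m)$ satisfies $\Hom_{K_m}(\tau_m,\Pi)\ne0$, then $\Pi$ has type $R$.
\item If $\Pi$ is generic of type $R$, then $\dim\Hom_{K_m}(\tau_m,\Pi)=1$.
\end{enumerate}
\end{theorem}

\subsection{Fundamental lemma}
Let $\tau$ be a representation of $\GL_n(\OO/\varpi^r)$, and let $\tau_m$ be a lift, with sign $\epsilon$. Define $f=\overline{\chi_\tau}$ on $K$ and $\varphi(g)=\epsilon\,\overline{\tr\tau_m(g\sigma)}$ on $K_m$. Extend both functions by zero.

\begin{lemma}\label{FL}
Let $\delta\in\GL_n(F)$ be regular semisimple, with centralizer $Z$. If $\delta$ is the norm of $\gamma\in F_m[\delta]^\times$, then
\[
\int_{Z\backslash\GL_n(F_m)}\varphi(g^{-1}\gamma\sigma(g))\,dg=\int_{Z\backslash\GL_n(F)}f(g^{-1}\delta g)\,dg.
\]
If $\delta$ is not a norm, the right hand side is zero.
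\end{lemma}
\begin{proof}
If $\delta$ stabilizes no lattice, both integrands vanish. Otherwise $\OO[\delta]$ is finite over $\OO$ and contains $\delta$ as a unit. Applying Lemma \ref{kott} to its finite quotients and passing to the limit, we find $\gamma\in\OO_m[\delta]^\times$ with norm $\delta$. We may compute with this $\gamma$.

The left hand side is a weighted sum over $Z$-orbits of $\OO_m$-lattices $M$ with $\gamma\sigma(M)=M$. Such a lattice is stable under $(\gamma\sigma)^m=\delta$, hence under $\gamma$, hence under $\sigma$. So the lattices that occur are exactly the $g\OO_m^n$ with $g\in\GL_n(F)$ and $g^{-1}\delta g\in K$. For such $g$, the reduction of $g^{-1}\gamma g$ is a Kottwitz element for the reduction of $g^{-1}\delta g$. Thus $\varphi(g^{-1}\gamma g)=f(g^{-1}\delta g)$, and the two sums agree term by term.
\end{proof}

\begin{proposition}\label{occur}
Let $\pi$ be a unitary supercuspidal representation of $\GL_n(F)$, and let $\Pi$ be its base change to $F_m$. If $\Hom_K(\tau,\pi)\ne0$, then $\Hom_{K_m}(\tau_m,\Pi)\ne0$.
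\end{proposition}
\begin{proof}
We use base change in positive characteristic \cite{HL}. The representation $\Pi$ is tempered, and its parameter is the restriction of that of $\pi$. It has a $\sigma$-intertwining operator $A$ such that $\tr(\Pi(\varphi)A)=\tr\pi(f)$ whenever $\varphi$ and $f$ match as in Lemma \ref{FL}. Here the right hand side is $\dim\Hom_K(\tau,\pi)$. The left hand side is the trace of an operator on $\Hom_{K_m}(\tau_m,\Pi)$.
\end{proof}

\subsection{Lifting of covers}
Assume that $R$ is multiplicity free. Write $R=\bigoplus_iR_i$, where each $R_i$ is a Frobenius orbit of $t_i$ irreducible summands, and put $n_i=\dim R_i$. Then $R_i$ is the type of a unitary supercuspidal representation $\pi_i$ of $\GL_{n_i}(F)$ with exactly $t_i$ unramified self-twists. Let $L=\prod_i\GL_{n_i}$ and $T_R=\prod_i\Res_{k_{t_i}/k}\mathbb G_m$.

We use two results of Bushnell and Kutzko.

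\begin{enumerate}
\item[(a)] (\cite[Chapters 3, 5, 6]{BK93}.) Each $\pi_i$ contains a maximal simple type $(J_i,\lambda_i)$. Here $J_i=\fJ_i^\times$ for an $\OO$-order $\fJ_i$, and there is an ideal $\fH_i\subseteq\fJ_i$ with a simple character $\theta_i$ of $1+\fH_i$. Modulo a high power of $\varpi$, the triple $(\fJ_i,\fH_i,\theta_i)$ is a Heisenberg triple, and $\lambda_i$ is as in Proposition \ref{heis} with $t=t_i$.
\item[(b)] (\cite{BK98,BK99}.) For a suitable choice of these types, $(J_L,\lambda_L)=(\prod J_i,\boxtimes\lambda_i)$ has a cover $(J,\lambda)$. Thus $J\cap L=J_L$ and $\lambda|_{J_L}=\lambda_L$. For every pair of opposite parabolic subgroups $LU$, $L\overline U$, we have $J=(J\cap\overline U)J_L(J\cap U)$, and $\lambda$ is trivial on the outer factors. An irreducible representation of $\GL_n(F)$ contains $\lambda$ if and only if it has type $R$. It then does so exactly once, since the $\pi_i$ are inertially inequivalent.
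\end{enumerate}

For $i\ne j$, let $\fJ_{ij}$ be the set of $x$ in the $(i,j)$ block with $1+x\in J$. Put
\[
\fJ=\bigoplus_i\fJ_i\oplus\bigoplus_{i\ne j}\fJ_{ij},\qquad\fH=\bigoplus_i\fH_i\oplus\bigoplus_{i\ne j}\fJ_{ij}.
\]

\begin{lemma}\label{order}
The set $\fJ$ is an $\OO$-order with $\fJ^\times=J$, and $\fH$ is an ideal contained in its radical. The group $1+\fH$ acts on $\lambda$ by a linear character $\theta$, and $B_\theta=\fJ$.
\end{lemma}
\begin{proof}
Comparing the decompositions in (b) for different $U$ shows that $J\cap U$ is the product of the groups $1+\fJ_{ij}$ it contains. Each $\fJ_i$ is generated additively by its units, so $\fJ_{ij}$ is a $(\fJ_i,\fJ_j)$-bimodule. Taking commutators gives $\fJ_{ij}\fJ_{jl}\subseteq\fJ_{il}$ for distinct $i,j,l$.

Let $x\in\fJ_{ij}$ and $y\in\fJ_{ji}$. Decompose $(1+x)(1+y)$ as in (b), in the opposite order. Its Levi component has entries $1+xy$ and $(1+yx)^{-1}$. This component lies in $J_L$ and acts trivially on $\lambda$. Hence $1+xy$ lies in $J_i$ and acts on $\lambda_i$ by a scalar. Replacing $x$ by $ax$, for $a\in\fJ_i$, shows that $xy$ lies in the radical of $\fJ_i$. Nondegeneracy of the commutator pairing then gives $xy\in\fH_i$.

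So $\fJ$ is a ring and $\fH$ is an ideal. By Gaussian elimination, each element of $1+\fH$ is the product of a lower unipotent element of $J$, an element of $\prod(1+\fH_i)$, and an upper unipotent element of $J$. It follows that $\fH$ lies in the radical, that $\fJ^\times=(1+\fH)J_L=J$, and that $1+\fH$ acts on $\lambda$ by scalars.

By Lemma \ref{lin}(2), $B_\theta$ is a subalgebra containing $J$. It also contains the idempotents $e_i$ of the blocks, since
\[
\theta(1+e_ib)=\theta_i(1+b_{ii})=\theta(1+be_i).
\]
These elements generate $\fJ$.
\end{proof}

After conjugating by an element of $L(F)$, we may assume $\fJ\subseteq M_n(\OO)$. We work modulo $\varpi^rM_n(\OO)$ for large $r$. Put $J_m=\fJ_m^\times$, and let $\lambda_{i,m}$ be the lifts given by Proposition \ref{heis}. For $g\in J_m$ with block diagonal part $b=(b_i)$, define
\begin{equation}\label{cover}
\lambda_m(g)=\theta_m(gb^{-1})\cdot\boxtimes_i\lambda_{i,m}(b_i).
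\end{equation}
This is a representation. Indeed, $\theta_m$ is a $J_m$-invariant linear character by Lemma \ref{lin}, and $\boxtimes\lambda_{i,m}$ acts by $\theta_m$ on $\prod(1+\fH_{i,m})$. By functoriality of $\Nm$, the representation $\lambda_m$ is trivial on $J_m\cap U$. Put
\[
\tau_m=\Ind_{J_m}^{K_m}\lambda_m.
\]
By \eqref{cover} and Proposition \ref{heis}(2), the characters of the $\tau_m$ form a geometric family.

By Proposition \ref{heis}(3), there is a constant $c$, independent of $m$, such that
\begin{equation}\label{dim}
\dim\tau_m\le q^{cm}\,\frac{|\GL_n(k_m)|}{|T_R(k_m)|},\qquad\text{with equality for }m=1.
\end{equation}
To see this, note that $[K_m:J_m]$ is a fixed power of $q^m$ times $|\GL_n(k_m)|$ divided by the order of the reductive quotient of $J_m$.

\subsection{Plancherel measures}
Let $\mu_m(R)$ be the total Plancherel measure of the tempered representations of $\GL_n(F_m)$ of type $R$.

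\begin{theorem}\label{planch}
If $R$ is multiplicity free with $s$ irreducible summands, then
\[
\mu_m(R)=q^{m(\Sw(\End R)-n^2+s)/2}\,\frac{|\GL_n(k_m)|}{|T_R(k_m)|}.
\]
\end{theorem}
\begin{proof}
This combines two known formulas. Since $R$ and its Swan conductors do not change under unramified extension, it is enough to treat $m=1$.

The first is the formal degree formula \cite{SZ96,AP}. It says that the unitary unramified twists of $\pi_i$ have total measure
\[
q^{(\Sw(\End R_i)-n_i^2+t_i)/2}\,\frac{|\GL_{n_i}(k)|}{q^{t_i}-1}.
\]
The second is Shahidi's formula for the Plancherel density \cite{Sha,BHK}; see \cite{HLo} for positive characteristic. For inertially inequivalent $\pi_i$, it says that passing from $L$ to $\GL_n$ multiplies the measure by
\[
\frac{|\GL_n(k)|}{|L(k)|}\prod_{i<j}q^{\,a(\pi_i\times\pi_j^\vee)-2n_in_j}.
\]
Here the conductor is $a(\pi_i\times\pi_j^\vee)=\Sw(R_i\otimes R_j^\vee)+n_in_j$, by \cite{LRS}. Multiplying the two formulas gives the result.
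\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Suppose first that $R$ is multiplicity free. We have already shown (1).

Let $\Pi_i$ be the base change of $\pi_i$ to $F_m$. Apply Proposition \ref{occur} to the representations induced from $\lambda_i$ and $\lambda_{i,m}$. It shows that $\lambda_{i,m}$ has a nonzero map to $\Pi_i$. Since $\lambda_m$ is trivial on $J_m\cap U$, the functions supported on $(LU)(F_m)J_m$ give a nonzero map from $\lambda_m$ to the representation induced from $\boxtimes\Pi_i$.

Every irreducible representation of type $R$ is fully induced from unramified twists of the same inertially inequivalent supercuspidals. So all of them have the same restriction to $K_m$. Hence $e=\dim\Hom_{K_m}(\tau_m,\Pi)$ is the same for all $\Pi$ of type $R$, and $e\ge1$. The Plancherel formula gives
\begin{equation}\label{PF}
\dim\tau_m=\int\dim\Hom_{K_m}(\tau_m,\Pi)\,d\mu(\Pi)\ge e\,\mu_m(R).
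\end{equation}

For $m=1$, property (b) shows that $\dim\tau_1=\mu_1(R)$. So the constant $c$ in \eqref{dim} equals the exponent $(\Sw(\End R)-n^2+s)/2$ in Theorem \ref{planch}. Therefore $\dim\tau_m\le\mu_m(R)$ for every $m$. By \eqref{PF}, we get $e=1$, which is (3). We also see that the representations of other types contribute zero to the integral.

Now let $\Pi'$ be irreducible of type $R'\ne R$. It is a subquotient of a representation induced from a supercuspidal representation of a Levi subgroup. The unitary unramified twists of that supercuspidal induce a tempered family of type $R'$ and of positive measure. All members of this family have the same restriction to $K_m$, and it contains that of $\Pi'$. Hence $\Hom_{K_m}(\tau_m,\Pi')=0$, which is (2).

Suppose next that $R$ is tame. It determines a Lusztig series of $\GL_n(k_m)$ for each $m$, and these series are compatible under the norm. Let $\tau_m$ be the representation $\rho_m$ of Theorem \ref{red} in this series. Then (1) holds by that theorem. Property (2) holds by the depth zero correspondence \cite{BH}. The representation $\tau_m$ is the Schneider--Zink type $\sigma_{\min}$ of this Bernstein component \cite{SchZ}. It occurs exactly once in each generic member \cite{P}, which is (3).

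Finally, suppose that wild inertia acts by a character. This character is invariant under the Weil group. It extends to the Weil group, because the tame quotient has no second cohomology with coefficients in $\mu_{p^\infty}$. So $R$ is the twist of a tame representation by a character $\chi$ of $F^\times$. We twist the representations of the tame case by $\chi\circ\Nm\circ\det$.
\end{proof}

\section{Proof of main result}

We return to the global notation. Let $\mathcal F_m$ be the function field of $X_m=X\otimes k_m$, with ad\`ele ring $\AA_m$. Put $G=\GL_n$ and $K=\prod_wG(\OO_w)$.

Apply Theorem \ref{local} at each $v\in S$, over the residue field of $v$. Taking the tensor product over the places of $X_m$ above $S$, we obtain a representation $\tau_m$ of $K$. It factors through $G_D(k_m)$, where $D$ is a fixed effective divisor supported on $S$ and $G_D=\Res_{\OO_D/k}\GL_n$. By Weil restriction, the characters of the $\tau_m$ form a geometric family on $G_D$.

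Fix a central id\`ele $a$ of degree one, and put
\[
\mathcal V_m=\Hom_K\bigl(\tau_m,\ \mathcal C^\infty(G(\mathcal F_m)a^{\ZZ}\backslash G(\AA_m))\bigr).
\]
This space is graded by $\deg\det$ modulo $n$. Let $\mathcal V_m^0$ be the part of degree zero.

\subsection{Spectral side}
\begin{proposition}\label{spec}
The functions in the image of any element of $\mathcal V_m$ are cuspidal, and $\dim\mathcal V_m^0=N(m)$.
\end{proposition}
\begin{proof}
Suppose some element has a nonzero constant term along a proper parabolic subgroup. Take a minimal such subgroup $P$, with Levi factor $M$. The constant term is then cuspidal on $M$. In each fixed multidegree, it lies in a finite dimensional space spanned by restrictions of forms in cuspidal representations of $M(\AA_m)$. Hence $\tau_m$ has a nonzero map to $\Ind_P^G(\boxtimes\pi_j)$ for some cuspidal representations $\pi_j$, unramified outside $S$.

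By Theorem \ref{local}(2), the types of the $\pi_j$ at each point $x$ add up to $R_x$. Let $R'_x$ be the type of $\pi_1$ at $x$. By class field theory, the central character of $\pi_1$ gives a rank one local system with monodromies $\det R'_x$. This contradicts general position.

Thus $\mathcal V_m=\bigoplus_\pi\Hom_K(\tau_m,\pi)$, where $\pi$ runs over cuspidal representations whose central character is trivial on $a$. The local components of $\pi$ are generic. By Theorem \ref{local}, the summand has dimension one if $\pi$ is unramified outside $S$ and has type $R_x$ at each $x$. Otherwise it is zero.

By the Langlands correspondence \cite{La}, cuspidal representations with these local properties correspond to irreducible Weil sheaves on $X_m\setminus S$ with semisimplified local monodromies $R$. General position makes every such sheaf geometrically irreducible. Conversely, an element of $E(R)$ fixed by the $m$-th power of Frobenius has a Weil structure over $k_m$, unique up to a scalar. So there are $N(m)$ classes of such representations modulo twisting by characters $z^{\deg\det}$. By Schur's lemma, none of them has a nontrivial self-twist of this form.

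Each class therefore contains exactly $n$ representations whose central character is trivial on $a$. Multiplication by $\zeta^{\deg\det}$, for $\zeta$ a primitive $n$-th root of unity, permutes the corresponding $n$ lines in $\mathcal V_m$ cyclically. Its fixed space is $\mathcal V_m^0$. So each class contributes one dimension to $\mathcal V^0_m$.
\end{proof}

\subsection{Geometric side}
\begin{proof}[Proof of Theorem \ref{main}]
The degree zero double cosets in $G(\mathcal F_m)\backslash G(\AA_m)/K$ are the isomorphism classes of vector bundles $\mathcal E$ of rank $n$ and degree zero on $X_m$. The class of $\mathcal E$ contributes $\dim\tau_m^{\Aut\mathcal E}$ to $\dim\mathcal V_m^0$, where $\Aut\mathcal E$ acts through its restriction to $D$.

Let $g$ be the genus of $X$. Suppose that two consecutive Harder--Narasimhan slopes of $\mathcal E$ differ by more than $2g-2+\deg D$. The corresponding subbundle $\mathcal E'$ then satisfies
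\[
H^1\bigl(X_m,\mathcal{H}om(\mathcal E/\mathcal E',\mathcal E')(-D)\bigr)=0.
\]
So at the points above $\mathcal E$, a function of level $D$ equals its constant term along the parabolic subgroup defined by $\mathcal E'$. By Proposition \ref{spec}, $\mathcal E$ contributes zero.

The remaining bundles have maximal slope at most a constant independent of $m$. The bundles satisfying this bound form an open substack $[Z/\GL_b]$ of the stack of bundles, where $Z$ is a $k$-scheme of finite type.

Let $Y$ be the $k$-scheme of triples $(z,\gamma,\iota)$, where $z\in Z$, $\gamma$ is an automorphism of the bundle $\mathcal E_z$, and $\iota$ is a trivialization of $\mathcal E_z|_D$. It is of finite type. The map $u(z,\gamma,\iota)=\iota\gamma\iota^{-1}$ is a morphism $Y\to G_D$. By Proposition \ref{spec},
\[
N(m)=\sum_{\mathcal E}\frac1{|\Aut\mathcal E|}\sum_{\gamma\in\Aut\mathcal E}\chi_{\tau_m}(\gamma|_D)
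=\sum_{y\in Y(k_m)}\frac{\chi_{\tau_m}(u(y))}{|(\GL_b\times G_D)(k_m)|},
\]
where $\mathcal E$ runs over the isomorphism classes of $k_m$-points of the substack. The summand on the right is a geometric family on $Y$, and $N(m)$ is an integer. By Lemma \ref{lef}, $N(m)$ is a Lefschetz function.
\end{proof}

\end{document}
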